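\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sh}{\mathsf{h}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}

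\title[Relaxation for anharmonic lattices]{Relaxation to equilibrium for anharmonic lattices with conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an unpinned anharmonic lattice with a uniformly convex potential, such as the Fermi--Pasta--Ulam $\beta$-chain, whose velocities are perturbed by a noise conserving energy and momentum. On the torus of side $N$, we prove that equilibrium space-time correlations of local Lipschitz observables are bounded by $C(t^{-d/2}+N^{-d})$. The proof controls the decay of a mutual information. It rests on an entropy inequality of Nash type for the noise, and on a virial inequality that transfers this estimate from the velocities to the positions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Anharmonic lattices are the basic microscopic models of heat conduction in solids, and proving that their correlations decay in time is a long-standing problem. A standard way to make it more accessible is to add a noise on the velocities that respects the conservation laws \cite{OVY,FFL}. Basile, Bernardin and Olla \cite{BBO} introduced a local noise of this kind which conserves both energy and momentum, and thereby retains the anomalous transport expected in low dimensions.

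When the interaction is harmonic, the correlations of this model satisfy closed equations, and their long-time behavior is well understood \cite{BBO,JKO}. For anharmonic interactions, nonlinear fluctuating hydrodynamics makes precise predictions \cite{Spohn}, but the rigorous results are of a different nature. The paper \cite{BBO} gives upper bounds on the finite-size Green--Kubo conductivity when $V''$ is bounded above and below. Scaling limits of equilibrium fluctuations are obtained in \cite{OS,OX}, for noises that also act on the positions. These statements concern time integrals or macroscopic fields. We are not aware of any rate of decay for local correlations, uniform in the volume, for an anharmonic potential.

Our purpose is to prove such a rate. The natural benchmark is the variance decay $t^{-d/2}$, which is known, sometimes up to a small loss, for several conservative dynamics \cite{BZ,JLQY,LY,CCR,GY}. All of these are reversible, and their noise acts on every variable. In the opposite, hypocoercive setting, entropy decay for the underdamped Langevin dynamics was recently obtained with sharp rates in \cite{Lu,LiLu}. There the noise is a thermostat, and the decay is exponential and comes from a logarithmic Sobolev inequality for the positions. For an unpinned lattice, no such inequality holds uniformly in the volume.

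Let $d\ge1$, $N\ge 8$ and $\Lambda=(\Z/N\Z)^d$. Each site $x$ carries a displacement $q_x\in\R$ and a momentum $p_x\in \R$. The energy is
\[
\cH(q,p)=\frac12|p|^2+U(q),\qquad U(q)=\sum_{x\in\Lambda}\sum_{i=1}^dV(q_{x+e_i}-q_x).
\]
We assume only that $V$ is smooth and that
\[
V''\ge\kappa>0 .
\]
This covers $V(r)=\frac12r^2+\frac{\alpha}3r^3+\frac{\beta}4r^4$ whenever $\alpha^2<3\beta$. To the Hamiltonian flow we add, with a strength $\gamma>0$, Brownian rotations of the momenta of any three consecutive sites, which preserve their sum and the sum of their squares. In dimension one this is exactly the unpinned model of \cite{BBO}; in higher dimensions it is its scalar analogue. We write $\eta_t=(q_t,p_t)$ for the process started from the Gibbs measure $\mu\propto e^{-\cH}$, and $P_t$ for its semigroup. Precise definitions are in Section~\ref{s.not}.

Set $\zeta_x=((q_{x+e_i}-q_x)_{1\le i\le d},\,p_x)$. We call an observable \emph{$R$-local} if it is given as a function of $(\zeta_x)_{x\in Q}$ for some cube $Q$ of side $R\le N$. We write $\Lip(f)$ for the Euclidean Lipschitz constant of this function.

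\begin{theorem}[Relaxation to equilibrium]\label{t.main}
There exists $C(d,\kappa,\gamma)<\infty$ such that for every $N\ge8$, every $R$-local $f$ and every $t>0$,
\begin{equation}\label{e.main}
\Var_\mu(P_tf)\le C\Lip(f)^2R^d\,\big(t^{-\frac d2}+N^{-d}\big).
\end{equation}
\end{theorem}

\begin{corollary}[Space-time correlations]\label{c.main}
Let $f$ and $g$ be $R$-local, in arbitrary cubes. For every $t>0$,
\begin{equation}\label{e.cor}
|\Cov(f(\eta_t),g(\eta_0))|\le C\Lip(f)\Lip(g)R^d\,\big(t^{-\frac d2}+N^{-d}\big).
\end{equation}
If instead the gradients of $f$ and $g$ are bounded by $L(1+|\cdot|)^a$, then there exists $C'(d,\kappa,\gamma,R,L,a)<\infty$ such that for $t\ge1$ and $T=\min(t,N^2)$,
\begin{equation}\label{e.cor2}
\Var_\mu(P_tf)+|\Cov(f(\eta_t),g(\eta_0))|\le C'\,T^{-\frac d2}\log^a(1+T).
\end{equation}
\end{corollary}

The bound \eqref{e.cor} applies to the stretch and the momentum, and \eqref{e.cor2} applies to the energy when $V$ is a polynomial. Since the constants do not depend on~$N$, the bounds pass to every limit point of the two-time laws as $N\to\infty$, with the term $N^{-d}$ removed. Other temperatures reduce to ours by a dilation of $(q,p)$, which leaves $\kappa$ and $\gamma$ unchanged.

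The estimate \eqref{e.main} cannot be improved in our class of potentials. Let $(\lambda_k)$ be the eigenvalues of the discrete Laplacian $-\Delta$. For $V(r)=r^2/2$, the semigroup preserves linear functions and their Fourier decomposition. On the $k$-th mode, the Dirichlet form is at most $C\lambda_k$ times the squared norm. Hence, for $f(q,p)=p_x$ and $t\ge1$,
\[
\Var_\mu(P_tf)\ge N^{-d}\sum_ke^{-C\lambda_kt}\ge c\,\big(t^{-\frac d2}+N^{-d}\big).
\]
In dimension one, $t^{-1/2}$ is also the height predicted in \cite{Spohn} for the sound peaks of even potentials, such as the $\beta$-chain. For generic potentials a faster decay is predicted, and we do not prove it. Nor do we treat non-convex potentials, or the noise that only swaps momenta.

\subsection{Sketch of proof for the overdamped dynamics}\label{ss.sketch}

We first explain the method on the simpler dynamics $\d q=-\partial U(q)\,\d t+\sqrt2\,\d W$, at equilibrium. Let $Y$ be a noisy measurement of the initial configuration, carrying $O(N^d)$ bits. The mutual information $\I(t)=I(Y;q_t)$ is non-increasing, and we want to show that
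\begin{equation}\label{e.sk}
\I(t)\le C\,(N^dt^{-\frac d2}+1).
\end{equation}
By a transport inequality, $N^{-d}\I(t)$ controls how well $Y$ predicts a local observable at time $t$. A suitable choice of $Y$ then gives the decay of the variance.

Fix a scale $\ell$, and let $O$ be a noisy observation of the Fourier modes of $q_t$ with wavelength larger than $\ell$. We have
\[
\I(t)\le I(Y;q_t\,|\,O)+I(q_t;O).
\]
Given $O$, the equilibrium measure satisfies a logarithmic Sobolev inequality with constant $C\ell^2$, so the first term is at most $-C\ell^2\I'(t)$. The second term does not involve the dynamics, and is of the order of the number of observed modes, $(N/\ell)^d$. Averaging over $[t/2,t]$, we find
\[
\I(t)\le C\,\frac{\ell^2}{t}\,\I(t/2)+C\,(N/\ell)^d .
\]
We take $\ell$ to be a small multiple of $\sqrt t$ and iterate to get \eqref{e.sk}. The splitting at the diffusive scale and the dyadic iteration are those used for $L^p$ norms in \cite[Sections~1.2 and~4]{GGM}, following \cite{JLQY}. Gaining convexity from a noisy observation is the mechanism of stochastic localization, see \cite{EM}.

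\subsection{Difficulties in the case of the Hamiltonian dynamics}

The arguments of \cite{JLQY,GGM} first localize $P_tf$ in a box of side about $\sqrt t$. Sound waves rule this out here. Working with information per site makes localization unnecessary, but two other obstacles remain.

The first is that the noise is degenerate even as a dynamics on the momenta: it cannot carry energy across a region where the momenta are all equal. Spectral gap estimates are insensitive to this, since they only need exchanges of momenta. Entropy estimates are more delicate. We obtain one with the diffusive constant $\ell^2$ by a recursion over overlapping sets. Each step produces an error on atypical configurations. These errors are summable because the conditional laws given $Y$ average to the equilibrium measure.

The second is that the noise does not act on the positions. We show that, on average over time, the positions cannot hold much more information than the momenta. For this we differentiate twice the Wasserstein distance from the law of $q_t$ to a fixed target measure. The computation is that of Lu \cite{Lu}, who takes the equilibrium as target; see also \cite{LiLu}. In low dimensions that target is too far away, and we use instead one that shares the long wavelengths of the current law. The resulting inequality loses no power of $\ell$, which is why we reach the exponent $d/2$.

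\subsection{Outline of the paper}

Section~\ref{s.not} sets up the notation and deduces Theorem~\ref{t.main} from a bound on mutual information, Theorem~\ref{t.info}. Section~\ref{s.noise} proves the entropy inequality for the noise. Section~\ref{s.proof} treats the positions and completes the proof. Three auxiliary estimates are proved in the appendix.

\section{Notation and reformulation}\label{s.not}

We write $n=N^d$. Constants $C,c$ depend only on $d,\kappa,\gamma$. The symbol $\nabla$ denotes the discrete gradient on $\Lambda$, and $\partial$ denotes derivatives in phase space. Let $\R_0^\Lambda$ be the space of vectors with zero sum, and $\tilde p$ the orthogonal projection of $p$ on $\R^\Lambda_0$. Displacements are measured from the center of mass, so the phase space is $\Omega=\R_0^\Lambda\times\R^\Lambda$. The measure $\mu$ is the product of $\pi\propto e^{-U}$ on $\R^\Lambda_0$ and of the standard Gaussian measure on $\R^\Lambda$.

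A \emph{triple} is a set $\tau=\{x,y,z\}$ of three distinct sites such that $x$ and $z$ are neighbors of $y$. We associate with it the vector field
\[
X_\tau=(p_y-p_z)\partial_{p_x}+(p_z-p_x)\partial_{p_y}+(p_x-p_y)\partial_{p_z},
\]
which rotates $(p_x,p_y,p_z)$ around $(1,1,1)$ at angular speed $\sqrt3$. Its sign plays no role. The generator of the process is
\[
\mathcal L=\mathcal A+\gamma\sum_\tau X_\tau^2,\qquad \mathcal A=\tilde p\cdot\partial_q-\partial U\cdot\partial_p .
\]
The fields $\mathcal A$ and $X_\tau$ are antisymmetric in $L^2(\mu)$. The adjoint semigroup $P_t^*$ is obtained by changing the sign of $\mathcal A$, or equivalently by conjugating $P_t$ with $p\mapsto-p$. The dynamics conserves
\[
\sC=\Big(\sum_xp_x,\ 2\cH\Big).
\]

We say that a function on $\Omega$ is \emph{regular} if it is smooth, strictly positive, and constant outside a compact set. The fields $\mathcal A$ and $X_\tau$ are smooth and tangent to the level sets of $\cH$, which are compact. They therefore generate a smooth stochastic flow \cite{Kunita}. In particular, if $\phi$ is regular, then $P_t^*\phi$ is jointly smooth in time and space, and is regular with a compact set that does not depend on $t$.

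We write $H(\cdot\,|\,\cdot)$ for relative entropy, $I$ for mutual information, $\sh$ for differential entropy, and $W_2$ for the Euclidean Wasserstein distance. We will use the following facts. Let $\nu\propto e^{-W}$ be a probability measure on a Euclidean space of dimension $k$, with $\partial^2W\ge M$ for a constant positive definite matrix $M$. Put $|z|_M^2=z\cdot Mz$.
\begin{itemize}
\item[(F1)] A $1$-Lipschitz function for $|\cdot|_M$ has variance at most $1$, and deviates from its mean by more than $r$ with probability at most $2e^{-r^2/2}$. In particular, the covariance matrix of $\nu$ is at most $M^{-1}$.
\item[(F2)] Any probability measure $\nu'$ can be coupled with $\nu$ in such a way that $\E|Z-Z'|_M^2\le2H(\nu'|\nu)$.
\item[(F3)] $\Var_\nu(W)\le k$.
\end{itemize}
For (F1) and (F2), see \cite[Chapters~4, 5 and~9]{BGL}; for (F3), see \cite{FMW}. They apply to $\mu$ with $|(q,p)|_M^2=\kappa|\nabla q|^2+|p|^2$.

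A \emph{measurement} is a random vector $Y$ which is conditionally independent of the trajectory $(\eta_t)_{t\ge0}$ given $\eta_0$, and such that $I(Y;\eta_0)<\infty$. The main estimate of the paper is the following.

\begin{theorem}[Loss of information]\label{t.info}
For every measurement $Y$ and $t>0$,
\begin{equation}\label{e.info}
I(Y;\eta_t\,|\,\sC)\le C\,\big(1+N^dt^{-\frac d2}+t^{-d}\,I(Y;\eta_0)\big).
\end{equation}
\end{theorem}

\begin{proof}[Proofs of Theorem~\ref{t.main} and Corollary~\ref{c.main} from Theorem~\ref{t.info}]
By (F1), we have $\Var_\mu(P_tf)\le\Var_\mu(f)\le C\Lip(f)^2$. We may thus assume that $t\ge1$ and $R\le N/4$. We also assume that $f$ has mean zero, and that $s:=\|P_tf\|_{L^2(\mu)}>0$. Let $f_x$ be the translate of $f$ by $x$, and set
\[
Y_x=s^{-1}P_tf_x(\eta_0)+G_x\qquad(x\in\Lambda),
\]
where the $G_x$ are independent standard Gaussians. Each $Y_x$ has variance $2$, so $I(Y;\eta_0)=\sh(Y)-\sh(G)\le\frac n2\log2$. Moreover $\E[Y_xf_x(\eta_t)]=s$, and the Cauchy--Schwarz inequality gives
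\begin{equation}\label{e.pred}
s^2\le2\,\E\big[\E[f_x(\eta_t)\,|\,Y]^2\big].
\end{equation}

Let $D\subset\Lambda$ be a slab of width $\lfloor N/2\rfloor$, and let $\eta_t^D$ consist of $q_t$ and of the momenta in $D$. By the chain rule, Lemma~\ref{l.cons} and Theorem~\ref{t.info},
\[
I(Y;\eta^D_t)\le I(\sC;\eta_t^D)+I(Y;\eta_t\,|\,\sC)\le C(1+nt^{-\frac d2}).
\]
There are at least $n/4$ sites $x$ for which the cube of $f_x$ lies in $D$, and each site belongs to at most $R^d$ of these cubes. We apply (F2) to the conditional law of $\eta^D_t$ given $Y$. Summing over these $x$, we obtain
\[
\sum_x\E\big[\E[f_x(\eta_t)\,|\,Y]^2\big]\le C\Lip(f)^2R^d\,I(Y;\eta_t^D).
\]
Together with \eqref{e.pred}, this proves \eqref{e.main}.

The same bound holds for $P_t^*$, by the symmetry $p\mapsto-p$. Since
\begin{equation}\label{e.split}
|\Cov(f(\eta_t),g(\eta_0))|^2\le\Var_\mu(P_{t/2}f)\,\Var_\mu(P^*_{t/2}g),
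\end{equation}
we get \eqref{e.cor}. For \eqref{e.cor2}, let $f^K$ be the composition of $f$ with the projection of $(\zeta_x)_{x\in Q}$ on the ball of radius $K$. Then $\Lip(f^K)\le L(1+K)^a$. The $\zeta_x$ are centered by translation invariance, so (F1) gives $\Var_\mu(f-f^K)\le C'e^{-K^2/C'}$. We apply \eqref{e.main} to $f^K$, with $K^2$ a large multiple of $\log(1+T)$, and use \eqref{e.split} again.
\end{proof}

\section{Entropy inequalities for the noise}\label{s.noise}

For $B\subset\Lambda$, we write $p_B=(p_x)_{x\in B}$ and
\[
\xi_B=\Big(\sum_{x\in B}p_x,\ \sum_{x\in B}p_x^2\Big),\qquad \G_B=\sigma(q,\ \xi_B,\ p_{\Lambda\setminus B}).
\]
Let $\Pi_B$ be the conditional expectation under $\mu$ given $\G_B$. When $|B|\ge3$, it averages $p_B$ uniformly over a sphere of dimension $|B|-2$. Note that $\G_B\subset\G_A$ if $A\subset B$, and that $\G_\Lambda=\sigma(q,\sC)$. With $\|\cdot\|$ the norm of $L^2(\mu)$, we set
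\[
\Var_B(u)=\|u-\Pi_Bu\|^2,\qquad \Ent_B(f)=\int f\log\frac f{\Pi_Bf}\,\d\mu .
\]
For a finite family of functions $u=(u_y)_y$, the quantities $\|u\|^2$, $\Var_B(u)$ and $\Ent_B(u^2)$ are understood to be summed over $y$.

A \emph{regular partition} is a finite family $\phi=(\phi_y)_y$ of regular functions with $\sum_y\phi_y=1$. Its dissipation is
\[
\cE(\phi)=\sum_\tau\|X_\tau\sqrt\phi\|^2 .
\]

\begin{theorem}[Nash inequality for the entropy]\label{t.nash}
For every regular partition $\phi$ and every $\ell\in[1,N]$,
\[
\Ent_\Lambda(\phi)\le C\,\big(\ell^2\cE(\phi)+(N/\ell)^d\big).
\]
\end{theorem}

We rely on two classical inequalities, see \cite[Section~5.7 and Lemma~5.1.4]{BGL}. The Poincar\'e and logarithmic Sobolev inequalities on the circle give, for every triple $\tau$,
\begin{equation}\label{e.circle}
\Var_\tau(u)\le\|X_\tau u\|^2,\qquad\Ent_\tau(u^2)\le\|X_\tau u\|^2 .
\end{equation}
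Rothaus' lemma, applied conditionally on $\G_B$, gives
\begin{equation}\label{e.roth}
\Ent_B((v+w)^2)\le\Ent_B(v^2)+2\|v\|^2\qquad\text{if $w$ is $\G_B$-measurable.}
\end{equation}
The proof of Theorem~\ref{t.nash} uses two further ingredients. The first is a variance estimate.

\begin{proposition}[Spectral gap]\label{p.gap}
If $\|X_\tau u\|^2\le j$ for every triple $\tau$, then for every $B\subset\Lambda$ with $|B|\ge3$,
\[
\Var_B(u)\le C\,|B|\diam(B)^2\,j .
\]
\end{proposition}

\begin{proof}
Permutations $\varsigma$ of $\Lambda$ act on the momenta and preserve $\mu$. Hence $\|u-u\circ\varsigma\|$ is subadditive under composition. Suppose that $\varsigma$ swaps two neighbors, and let $\tau$ be a triple containing them. Then $\Pi_\tau u$ is invariant under $\varsigma$, and \eqref{e.circle} gives $\|u-u\circ\varsigma\|\le2\sqrt j$. The transposition of two sites at graph distance $r$ is a product of $2r-1$ such swaps, so it satisfies $\|u-u\circ\varsigma\|\le4r\sqrt j$.

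Let $A\subset B$ have three elements, and let $\tau$ be a triple that meets $A$. Let $\varsigma$ be a product of at most two disjoint transpositions exchanging $A\setminus\tau$ with $\tau\setminus A$. The function $(\Pi_\tau u)\circ\varsigma$ is $\G_A$-measurable, so
\[
\|u-\Pi_Au\|\le\|u-u\circ\varsigma\|+\|u-\Pi_\tau u\|\le C\diam(B)\sqrt j .
\]
The conclusion follows from Lemma~\ref{l.kac}.
\end{proof}

The second ingredient is a quasi-factorization of the entropy, in the spirit of \cite{Cesi}.

\begin{proposition}[Overlapping sets]\label{p.two}
Let $A_1,A_2\subset\Lambda$ have at least three elements each. Let $B=A_1\cup A_2$ and $A_0=A_1\cap A_2$, and assume that $|A_0|\ge2$. There exists a function $k>0$ on $\Omega$, with $\log k\in L^1(\mu)$, such that for every bounded $f\ge0$,
\begin{equation}\label{e.two}
\Ent_B(f)\le\Ent_{A_1}(f)+\Ent_{A_2}(f)+\int f\log k\,\d\mu,
\end{equation}
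and for every $\beta\ge0$,
\begin{equation}\label{e.tail}
\int(\log k-\beta)_+\,\d\mu\le C\,\frac{|A_1|}{|A_0|}\,e^{-\beta/8}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $S_1=B\setminus A_1$ and $S_2=B\setminus A_2$ are not empty, since otherwise $k=1$ works. Let $g_m$ be the density of $\xi_A$ when $|A|=m$, and set
\[
k=\frac{g_{|A_0|}(\xi_{A_0})\,g_{|B|}(\xi_B)}{g_{|A_1|}(\xi_{A_1})\,g_{|A_2|}(\xi_{A_2})}.
\]
Let $\bar\mu$ be the conditional law of $p_B$ given $\G_B$. We denote by subscripts $1$, $2$ and $12$ the marginals on $S_1$, $S_2$ and $S_1\cup S_2$. With respect to the Gaussian measure, $\bar\mu_i$ has density $g_{|A_i|}(\xi_{A_i})/g_{|B|}(\xi_B)$, and $\bar\mu_{12}$ has density $g_{|A_0|}(\xi_{A_0})/g_{|B|}(\xi_B)$. Thus $k$ is the density of $\bar\mu_{12}$ with respect to $\bar\mu_1\otimes\bar\mu_2$. For every probability measure $\nu$ with a bounded density with respect to $\bar\mu$, we deduce
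\[
H(\nu|\bar\mu)\ge H(\nu_{12}|\bar\mu_1\otimes\bar\mu_2)-\int\log k\,\d\nu\ge H(\nu_1|\bar\mu_1)+H(\nu_2|\bar\mu_2)-\int\log k\,\d\nu ,
\]
that is,
\[
H(\nu|\bar\mu)\le\sum_{i=1}^2\big(H(\nu|\bar\mu)-H(\nu_i|\bar\mu_i)\big)+\int\log k\,\d\nu .
\]
We take $\nu=(f/\Pi_Bf)\bar\mu$, multiply by $\Pi_Bf$ and integrate. Since $\G_{A_i}$ is generated by $\G_B$ and $p_{S_i}$, this yields \eqref{e.two}.

By H\"older's inequality and Lemma~\ref{l.dens}, $\log k$ is integrable and
\[
\int k^{1/8}\,\d\mu\le C\Big(\frac{|A_1||A_2|}{|A_0||B|}\Big)^{1/8}\le C\,\frac{|A_1|}{|A_0|}.
\]
Since $x_+\le8e^{x/8}$, the bound \eqref{e.tail} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.nash}]
We replace $\phi$ by the family of all translates of the functions $\phi_y/n$. This changes neither side of the inequality. Set $u=\sqrt\phi$. Now $\|X_\tau u\|$ takes the same value on the $n$ distinct translates of $\tau$, so that
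\[
\|X_\tau u\|^2\le j:=\cE(\phi)/n\qquad\text{for every triple }\tau .
\]

\emph{Step 1: one step of the recursion.} For $|B|\ge3$, define
\[
v_B=u-\Pi_Bu,\qquad e(B)=\Ent_B(v_B^2)+2\|v_B\|^2 .
\]
If $A\subset B$, then $u-v_A$ and $v_B-v_A$ are $\G_A$-measurable. By \eqref{e.roth},
\begin{equation}\label{e.eA}
\Ent_A(\phi)\le e(A),\qquad\Ent_A(v_B^2)\le e(A).
\end{equation}
Since $\sum_yu_y^2=1$, we have $\sum_yv_{B,y}^2\le4$ pointwise. In the setting of Proposition~\ref{p.two}, we apply \eqref{e.two} to each $v_{B,y}^2$, and use $\log k\le\beta+(\log k-\beta)_+$. With \eqref{e.eA} and \eqref{e.tail}, we obtain for every $\beta\ge0$
\begin{equation}\label{e.rec}
e(B)\le e(A_1)+e(A_2)+(2+\beta)\Var_B(u)+C\,\frac{|A_1|}{|A_0|}\,e^{-\beta/8}.
\end{equation}
For a triple, \eqref{e.circle} gives $e(\tau)\le3j$.

\emph{Step 2: ordering the sites.} Let $N'\in[N,2N)$ be a power of $2$. The Hilbert curve \cite{Butz} enumerates $\{0,\dots,N'-1\}^d$ by a nearest-neighbor path that visits the points of each dyadic subcube consecutively. Any $m$ consecutive points therefore lie in at most two adjacent dyadic cubes of side at most $2m^{1/d}$. We project this path on $\Lambda$. This gives a sequence $z_1,\dots,z_{n'}$, with $n\le n'\le2^dn$, which visits each site at least once and at most $2^d$ times. Any three consecutive terms form a triple. For an interval of indices $J$, set $B(J)=\{z_i:i\in J\}$. Then
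\begin{equation}\label{e.geom}
\diam B(J)\le C|J|^{1/d},\qquad 2^{-d}|J|\le|B(J)|\le|J|,
\end{equation}
and $|B(J)|\ge2$ if $|J|\ge2$.

\emph{Step 3: scales below $\ell$.} Fix $\lambda(d)\in(1,2)$ such that $\lambda^{1+2/d}>2$, and define
\[
m_0=3,\qquad m_{i+1}=2+\lceil\lambda(m_i-2)\rceil .
\]
Then $2m_i-m_{i+1}\ge\max(2,cm_i)$. Let $r$ be the largest index with $m_r\le\max(3,\ell^d)$. We have $c\ell^d\le m_r\le\min(n,3\ell^d)$, and $m_i\le3\lambda^{i-r}m_r$ for $i\le r$.

Let $e_i$ be the maximum of $e(B(J))$ over intervals of length $m_i$. An interval of length $m_i$ is the union of two intervals of length $m_{i-1}$, whose overlap has length at least $\max(2,cm_{i-1})$. We use \eqref{e.rec} with $\beta=8(r-i)$, together with \eqref{e.geom} and Proposition~\ref{p.gap}. For $1\le i\le r$, this gives
\[
e_i\le2e_{i-1}+C(1+r-i)\,m_i^{1+2/d}j+C\exp(i-r).
\]
Since $e_0\le3j$, we deduce
\begin{equation}\label{e.er}
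e_r\le C\sum_{k=0}^r2^k\Big((1+k)\lambda^{-k(1+2/d)}m_r^{1+2/d}j+\exp(-k)\Big)\le C(\ell^{d+2}j+1).
\end{equation}

\emph{Step 4: scales above $\ell$.} We cover $\{1,\dots,n'\}$ from left to right by intervals $J_1,\dots,J_K$ of length $m_r$, with $K\le Cn\ell^{-d}$, in such a way that each shares at least $m_r/2$ indices with the previous one. We apply \eqref{e.two} to each $\phi_y$, with $A_1=B(J_{i+1})$ and $A_2=B(J_1\cup\dots\cup J_i)$. Since $\sum_y\phi_y=1$, the error terms add up to $\int\log k\,\d\mu$, which is at most $C$ by \eqref{e.tail} and \eqref{e.geom}. By induction on $i$ and \eqref{e.eA},
\[
\Ent_\Lambda(\phi)\le K(e_r+C).
\]
In view of \eqref{e.er}, this is at most $C(\ell^2nj+n\ell^{-d})$, as announced.
\end{proof}

\section{Proofs of the main results}\label{s.proof}

We call a measurement $Y$ \emph{regular} if it takes finitely many values and $\P[Y=y\,|\,\eta_0]=\phi_y(\eta_0)$ for a regular partition $\phi$. In this case $\P[Y=y\,|\,\eta_s]=P_s^*\phi_y(\eta_s)$, and $P_s^*\phi$ is again a regular partition. We write
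\[
a(s)=I(Y;q_s\,|\,\sC),\qquad b(s)=I(Y;p_s\,|\,q_s,\sC)=\Ent_\Lambda(P_s^*\phi).
\]
Theorem~\ref{t.nash} controls $b$, and the next proposition controls $a$ in terms of $b$. Let $\omega_t$ be the probability measure on $[t/2,t]$ with density $16t^{-2}(t/4-|s-3t/4|)$.

\begin{proposition}\label{p.goal}
For every regular measurement, $t\ge1$ and $1\le\ell\le\min(N,\sqrt t)$,
\[
\int a\,\d\omega_t\le C\Big(\int b\,\d\omega_t+\frac{\ell^2}{t^2}\,a(3t/4)+(N/\ell)^d\Big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.info} from Proposition~\ref{p.goal}]
Assume first that $Y$ is regular, and let
\[
\I(s):=a(s)+b(s)=I(Y;\eta_s\,|\,\sC)=I(Y;\eta_s)-I(Y;\sC).
\]
An integration by parts gives $\I'(s)=-4\gamma\,\cE(P_s^*\phi)\le 0$. The density of $\omega_t$ is at most $4/t$, so Theorem~\ref{t.nash} yields
\[
\int b\,\d\omega_t\le C\Big(\frac{\ell^2}t\,\I(t/2)+(N/\ell)^d\Big).
\]
We also have $a(3t/4)\le\I(t/2)$. By Proposition~\ref{p.goal}, there exists $C_1$ such that
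\[
\I(t)\le\int\I\,\d\omega_t\le C_1\Big(\frac{\ell^2}t\,\I(t/2)+(N/\ell)^d\Big).
\]
Fix $\delta\in(0,1]$ with $C_1\delta^2\le2^{-d}$. For $t\ge\delta^{-2}$, the choice $\ell=\min(N,\delta\sqrt t)$ gives
\[
\I(t)\le2^{-d}\,\I(t/2)+C(nt^{-\frac d2}+1).
\]
We iterate until the time falls below $\delta^{-2}$, and then use $\I(s)\le\I(0)\le I(Y;\eta_0)$. The error terms form convergent geometric series, and we obtain \eqref{e.info}.

If $Y$ takes finitely many values, its likelihoods $(\phi_y)$ are limits in $L^1(\mu)$ of regular partitions. Both sides of \eqref{e.info} pass to the limit, because $P_t^*$ and conditional expectations contract $L^1(\mu)$, and $x\log x$ is uniformly continuous on $[0,1]$. For a general measurement, we take finite quantizations increasing to $Y$. Along them, $I(Y;\eta_0)$, $I(Y;\eta_t)$ and $I(Y;\sC)$ converge to their finite values.
\end{proof}

It remains to prove Proposition~\ref{p.goal}.

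\subsection{Position control: virial inequality}

Let $\phi$ be a regular function with $\int\phi\,\d\mu=1$. Under the measure $(P_s^*\phi)\mu$, we let $\rho_s$ be the law of $q$, which we identify with its Lebesgue density on $\R_0^\Lambda$. We let $v_s(q)$ and $\Sigma_s(q)$ be the conditional mean and covariance of $\tilde p\in\R^\Lambda_0$ given $q$. Define
\begin{equation}\label{e.G}
G_\phi(s)=\frac12\int\big(|v_s|^2+\tr\Sigma_s-(n-1)-\log\det\Sigma_s\big)\,\d\rho_s .
\end{equation}
The integrand, with the factor $\frac12$, is the entropy of the Gaussian law $\mathcal N(v_s,\Sigma_s)$ relative to the standard one. In particular, $\int|v_s|^2\,\d\rho_s\le2G_\phi(s)$.

The following lemma adapts the acceleration and stress estimates of \cite[Sections~4 and~5]{Lu} to our noise and to an arbitrary target. The integration by parts against the Brenier map goes back to \cite{CE}.

\begin{lemma}\label{l.virial}
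For every $t>0$ and every probability measure $\sigma$ on $\R^\Lambda_0$ with $H(\sigma|\pi)<\infty$,
\[
\int H(\rho_s|\pi)\,\d\omega_t(s)\le H(\sigma|\pi)+\frac{16}{t^2}\,W_2^2(\rho_{3t/4},\sigma)+C\int G_\phi\,\d\omega_t .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: moment equations.} The fields $\rho,v,\Sigma$ are smooth in $(s,q)$, with $\rho>0$ and $\Sigma>0$. Outside a fixed compact set, we have $v=0$, $\Sigma=\Id$, and $\rho$ is a constant multiple of $e^{-U}$.

Let $K_\tau$ be the orthogonal projection on the vectors supported in $\tau$ with zero sum. A direct computation gives $X_\tau^2p=-3K_\tau p$. With $K=3\gamma\sum_\tau K_\tau$, we thus have $\mathcal L\tilde p=-\partial U-K\tilde p$, and
\begin{equation}\label{e.K}
|w\cdot Kv|\le C\,|\nabla w|\,|v|\qquad(v,w\in\R^\Lambda).
\end{equation}
We test the evolution against functions of $q$, and against such functions multiplied by $\tilde p$. This gives
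\[
\partial_s\rho+\dv(\rho v)=0,\qquad\partial_s(\rho v)+\dv\big(\rho\,(v\otimes v+\Sigma)\big)=-\rho\,\partial U-\rho\,Kv .
\]
Hence $\rho_s$ is transported by the flow of the smooth, compactly supported field $v_s$. The acceleration of this flow is the compactly supported field
\begin{equation}\label{e.acc}
\alpha:=\partial_sv+(v\cdot\partial)v=-\rho^{-1}\dv(\rho\Sigma)-\partial U-Kv .
\end{equation}

\emph{Step 2: the second derivative.} By (F2), $\sigma$ has a finite second moment. The function $\Phi(s)=\frac12W_2^2(\rho_s,\sigma)$ is continuous. Fix $s>0$. By the theorems of Brenier and McCann \cite[Theorems~2.12 and~4.8]{Villani}, the optimal map from $\rho_s$ to $\sigma$ is the gradient $T$ of a convex function $\psi$. This function is finite everywhere since $\rho_s>0$. Its distributional Hessian is a nonnegative matrix-valued measure, and the density $M$ of the absolutely continuous part satisfies
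\begin{equation}\label{e.MA}
\rho_s(q)=\sigma(T(q))\det M(q)\qquad\text{almost everywhere.}
\end{equation}
Put $w(q)=q-T(q)$. Let $\Psi_h$ be the flow of $v$ from time $s$ to time $s+h$. Then $\Phi(s+h)\le\frac12\int|\Psi_h-T|^2\,\d\rho_s$, with equality at $h=0$. Therefore
\begin{equation}\label{e.second}
\limsup_{h\to0}\frac{\Phi(s+h)+\Phi(s-h)-2\Phi(s)}{h^2}\le\int\big(|v|^2+w\cdot\alpha\big)\,\d\rho_s .
\end{equation}

\emph{Step 3: the virial term.} Let $\chi\ge 0$ be a smooth, compactly supported function equal to $1$ on the support of $\alpha$. We insert \eqref{e.acc} and integrate by parts. Since $\Sigma>0$, the singular part of the Hessian of $\psi$ has a favorable sign, and
\[
\int w\cdot\alpha\,\d\rho_s\le\int\chi\,\big(\tr(\Sigma(\Id-M))-w\cdot\partial U-w\cdot Kv\big)\,\d\rho_s+\int w\cdot\Sigma\,\partial\chi\,\d\rho_s .
\]
We bound the three terms in parentheses pointwise. Applying $x\ge1+\log x$ to the eigenvalues of $\Sigma^{1/2}M\Sigma^{1/2}$, we get
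\[
\tr(\Sigma(\Id-M))\le\tr\Sigma-(n-1)-\log\det\Sigma-\log\det M .
\]
By the convexity assumption and \eqref{e.K},
\[
-w\cdot\partial U-w\cdot Kv\le U(T)-U-\frac\kappa2|\nabla w|^2+C|\nabla w||v|\le U(T)-U+C|v|^2 .
\]
Finally, \eqref{e.MA} shows that
\[
U(T)-U-\log\det M=\log\frac{\d\sigma}{\d\pi}(T)-\log\frac{\d\rho_s}{\d\pi}.
\]
The sum of these bounds is integrable with respect to $\rho_s$. We let $\chi$ increase to $1$, with $\partial\chi\to0$ uniformly. We conclude that the right side of \eqref{e.second} is at most
\[
g(s):=C\,G_\phi(s)+H(\sigma|\pi)-H(\rho_s|\pi).
\]

\emph{Step 4: integration in time.} The function $g$ is continuous. Subtracting a second primitive of $g$ from $\Phi$ leaves a continuous function whose upper symmetric second derivative is nonpositive everywhere. By Schwarz's theorem, this function is concave. Hence
\[
\Phi(t/2)+\Phi(t)-2\Phi(3t/4)\le\frac{t^2}{16}\int g\,\d\omega_t .
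\]
Since $\Phi\ge0$, the lemma follows.
\end{proof}

\subsection{Choice of the target measure}

We need a target that has little entropy and is close to the current law. We build it from the observation $O$ of Subsection~\ref{ss.sketch}.

\begin{lemma}\label{l.target}
Let $q$ have law $\pi$, let $Y$ take finitely many values, and let $\rho_y$ be the law of $q$ given $Y=y$. For every $\ell\in[1,N]$, there exist probability measures $\sigma_y$ such that
\[
\E\,H(\sigma_Y|\pi)\le C(N/\ell)^d,\qquad\E\,W_2^2(\rho_Y,\sigma_Y)\le C\ell^2\,I(Y;q).
\]
\end{lemma}

\begin{proof}
Let $\mathsf P$ be the spectral projection of $-\Delta$ on the eigenvalues in $(0,\ell^{-2}]$. Set $O=\ell^{-1}\mathsf Pq+G$, where $G$ is a standard Gaussian vector in the range of $\mathsf P$, independent of $(Y,q)$. The law $\pi_O$ of $q$ given $O$ is proportional to $\exp(-U(q)-\frac12|O-\ell^{-1}\mathsf Pq|^2)$. The Hessian of its potential is at least
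\begin{equation}\label{e.hess}
-\kappa\Delta+\ell^{-2}\mathsf P\ge\min(\kappa,1)\,\ell^{-2}\Id\qquad\text{on }\R^\Lambda_0 .
\end{equation}
Given $(Y,q,O)$, we draw $q'$ according to $\pi_O$, and we let $\sigma_y$ be the law of $q'$ given $Y=y$.

The variable $q'$ has law $\pi$, so $\E\,H(\sigma_Y|\pi)=I(Y;q')\le I(q;O)$. By (F1), the covariance of $q$ is at most $(-\kappa\Delta)^{-1}$. The eigenvalues of $-\Delta$ satisfy $\lambda_k\ge16|k|^2/N^2$, for $k\in\Z^d\cap(-N/2,N/2]^d$. Since Gaussian laws maximize entropy,
\[
I(q;O)=\sh(O)-\sh(G)\le\frac12\sum_{0<|k|\le N/\ell}\log\Big(1+\frac{(N/\ell)^2}{16\kappa|k|^2}\Big)\le C(N/\ell)^d .
\]

The measures $\rho_y$ and $\sigma_y$ are mixtures, with the same weights, of the law of $q$ given $(Y,O)$ and of $\pi_O$ respectively. By the convexity of $W_2^2$, (F2) and \eqref{e.hess},
\[
\E\,W_2^2(\rho_Y,\sigma_Y)\le C\ell^2\,I(Y;q\,|\,O).
\]
Finally, $I(Y;q\,|\,O)\le I(Y;q,O)=I(Y;q)$.
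\end{proof}

\subsection{Conclusion}

Proposition~\ref{p.goal} is stated conditionally on $\sC$, whereas Lemma~\ref{l.virial} requires smooth densities. We therefore add to $Y$ a smoothed version of $\sC$, and check that the estimates do not depend on the smoothing.

Let $Y$ be a regular measurement. Let $(\psi_z)$ be a finite partition of unity on $\R^2$, made of smooth positive functions that are constant outside a compact set. Let $Z$ be a random variable that equals $z$ with probability $\psi_z(\sC)$, conditionally on $Y$ and on the trajectory. Then $(Y,Z)$ is a regular measurement. We write $\phi_{y,z}$ for the density of $\eta_0$ with respect to $\mu$ given $(Y,Z)=(y,z)$, and $\bar G(s)=\E\,G_{\phi_{Y,Z}}(s)$.

\begin{lemma}\label{l.gauss}
We have $\bar G(s)\le2b(s)+C$, where $C$ does not depend on $(\psi_z)$.
\end{lemma}

\begin{proof}
We drop the index $s$. Let $v$ and $\Sigma$ be the mean and covariance of $\tilde p$ given $(Y,Z,q)$. We split $\R_0^\Lambda$ into two orthogonal $\Sigma$-invariant subspaces $F_1$ and $F_2$, whose dimensions differ by at most one, and which depend measurably on $(Y,Z,q)$. Let $\Gamma_i$ be the standard Gaussian measure on $F_i$.

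The entropy of $\mathcal N(v,\Sigma)$ relative to the standard Gaussian measure is the sum of the relative entropies of its two projections. Among laws with given mean and covariance, the Gaussian one has the least entropy relative to $\Gamma_i$. Let $\nu$ be the law of $\tilde p$ given $(Y,Z,q,\sC)$, and $\nu_i$ its projection on $F_i$. By the convexity of relative entropy, we obtain
\[
\bar G\le\E\,H(\nu_1|\Gamma_1)+\E\,H(\nu_2|\Gamma_2).
\]

The radius $r=|\tilde p|$ is a function of $(q,\sC)$. Let $\upsilon$ be the uniform measure on the sphere of radius $r$ in $\R^\Lambda_0$. Since $Z$ is conditionally independent of the other variables given $\sC$,
\[
\E\,H(\nu|\upsilon)=I(Y,Z;p\,|\,q,\sC)=b .
\]
Let $\chi_k$ be the density of the chi-square law with $k$ degrees of freedom. The projection of $\upsilon$ on $F_1$ has density $x\mapsto\chi_{\dim F_2}(r^2-|x|^2)/\chi_{n-1}(r^2)$ with respect to $\Gamma_1$. By Lemma~\ref{l.dens}, this is at most $C/(\sqrt n\,\chi_{n-1}(r^2))$. Thus
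\[
H(\nu_1|\Gamma_1)\le H(\nu|\upsilon)+C-\log\big(\sqrt n\,\chi_{n-1}(r^2)\big).
\]
The variable $r^2$ has density $\chi_{n-1}$, so Lemma~\ref{l.dens} and Jensen's inequality give $\E\,H(\nu_1|\Gamma_1)\le b+C$. The same bound holds for $F_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.goal}]
We apply Lemma~\ref{l.target} to $q_{3t/4}$ and $(Y,Z)$. We then apply Lemma~\ref{l.virial} to each $\phi_{y,z}$, with the corresponding target, and average over $(y,z)$. Using Lemma~\ref{l.gauss}, we get
\begin{equation}\label{e.last}
\int I(Y,Z;q_s)\,\d\omega_t(s)\le C\Big((N/\ell)^d+\frac{\ell^2}{t^2}\,I(Y,Z;q_{3t/4})+\int b\,\d\omega_t\Big).
\end{equation}
By data processing and Lemma~\ref{l.cons},
\[
I(Y,Z;q_{3t/4})\le I(Y,\sC;q_{3t/4})\le a(3t/4)+C .
\]
Since $\ell^2/t^2\le1\le(N/\ell)^d$, the right side of \eqref{e.last} is bounded as required, uniformly in $(\psi_z)$.

We now choose a sequence of partitions $(\psi_z)$, indexed by points $z\in\R^2$, along which $Z\to\sC$ in probability. Mutual information is lower semicontinuous under convergence in law. Hence, for every $s$,
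\[
\liminf I(Y,Z;q_s)\ge I(Y,\sC;q_s)\ge a(s).
\]
Fatou's lemma completes the proof.
\end{proof}

This proves Theorem~\ref{t.info}, and with it Theorem~\ref{t.main} and Corollary~\ref{c.main}.

\appendix

\section{Technical lemmas}

The first lemma is a spectral gap for three-body collisions on the complete graph. We prove it by the induction of Carlen, Carvalho and Loss \cite{CCL}.

\begin{lemma}\label{l.kac}
For every $B\subset\Lambda$ with $|B|\ge3$ and every finite family $u$ in $L^2(\mu)$,
\[
\Var_B(u)\le C\,|B|\max_{A\subset B,\ |A|=3}\Var_A(u).
\]
\end{lemma}

\begin{proof}
Let $m=|B|\ge4$, and condition on $\G_B$. After centering and scaling, $p_B$ is uniform on the unit sphere of a Euclidean space of dimension $m-1$. The operator $\Pi_{B\setminus\{x\}}$ is the conditional expectation given the coordinate along a unit vector $w_x$, and $w_x\cdot w_y=s:=-1/(m-1)$ for $x\ne y$.

On spherical harmonics of degree $k\ge1$, this operator is the orthogonal projection on the zonal harmonic with pole $w_x$. Two distinct normalized zonal harmonics have scalar product
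\[
\theta_k=\E\big(s+i\sqrt{1-s^2}\,\varpi\big)^k,
\]
where $\varpi$ is a coordinate of a uniform point on the unit sphere of $\R^{m-2}$. This is Laplace's formula for the Gegenbauer polynomials. The nonzero eigenvalues of $\sum_x\Pi_{B\setminus\{x\}}$ in degree $k$ are those of the Gram matrix, so they belong to $\{1+(m-1)\theta_k,\,1-\theta_k\}$. Using $\E\varpi^2=1/(m-2)$, we find $\theta_1=\theta_2=s$. For $k\ge3$,
\[
|\theta_k|\le\E\big(s^2+(1-s^2)\varpi^2\big)^{3/2},
\]
and the right side is both smaller than $1$ and at most $Cm^{-3/2}$.

On functions of mean zero, the norm $L_m$ of $\sum_x\Pi_{B\setminus\{x\}}$ therefore satisfies $L_m<m$ and $L_m\le1+Cm^{-1/2}$. It follows that
\[
\Var_B(u)\le\frac m{m-L_m}\cdot\frac1m\sum_{x\in B}\Var_{B\setminus\{x\}}(u).
\]
We iterate down to sets of size three. The product of the factors $i/(i-L_i)$ over $4\le i\le m$ is at most $Cm$, because $\sum_ii^{-3/2}<\infty$.
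\end{proof}

\begin{lemma}\label{l.dens}
Let $Q_k$ be a chi-square variable with $k$ degrees of freedom and density $\chi_k$. Then $\sup\chi_k\le Ck^{-1/2}$ for $k\ge2$, and
\[
\E\big(\sqrt k\,\chi_k(Q_k)\big)^{\pm1/2}\le C\qquad(k\ge1).
\]
If $|A|=m\ge2$, then $\xi_A$ has a density $g_m$ under $\mu$, and $\E\big(m\,g_m(\xi_A)\big)^{\pm1/2}\le C$.
\end{lemma}

\begin{proof}
The first bound follows from Stirling's formula. Let $\psi$ be the density of $(Q_k-k)/\sqrt k$, whose second moment is $2$. The two expectations are $\int\psi^{3/2}$ and $\int\psi^{1/2}$. The former is bounded by the first claim if $k\ge2$, and is finite if $k=1$. For the latter,
\[
\Big(\int\psi^{1/2}\Big)^2\le\int(1+x^2)\psi(x)\,\d x\int\frac{\d x}{1+x^2}\le C .
\]
Finally, $\xi_A$ has the law of $(\sqrt m\,G,\ G^2+Q_{m-1})$, where $G$ is an independent standard Gaussian, with density $\varphi$. Hence $m\,g_m(\xi_A)=\varphi(G)\sqrt m\,\chi_{m-1}(Q_{m-1})$, and the last claim follows.
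\end{proof}

\begin{lemma}\label{l.cons}
If $D\subset\Lambda$ and $|D|\le n/2$, then $I(\sC;q,p_D)\le C$ under $\mu$.
\end{lemma}

\begin{proof}
The variable $\sC$ is the sum of a function of $(q,p_D)$ and of the independent variable $\xi_{\Lambda\setminus D}$. Thus $I(\sC;q,p_D)=\sh(\sC)-\sh(\xi_{\Lambda\setminus D})$. By (F3), both coordinates of $\sC$ have variance at most $6n$, so $\sh(\sC)\le\log n+C$. By Lemma~\ref{l.dens} and Jensen's inequality, $\sh(\xi_{\Lambda\setminus D})\ge\log n-C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} D.~Bakry, I.~Gentil, M.~Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

\bibitem{BBO} G.~Basile, C.~Bernardin, S.~Olla. Thermal conductivity for a momentum conservative model. \emph{Comm. Math. Phys.} 287 (2009), 67--98.

\bibitem{BZ} L.~Bertini, B.~Zegarlinski. Coercive inequalities for Kawasaki dynamics: the product case. \emph{Markov Process. Related Fields} 5 (1999), 125--162.

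\bibitem{Butz} A.~R. Butz. Alternative algorithm for Hilbert's space-filling curve. \emph{IEEE Trans. Comput.} C-20 (1971), 424--426.

\bibitem{CCR} N.~Cancrini, F.~Cesi, C.~Roberto. Diffusive long-time behavior of Kawasaki dynamics. \emph{Electron. J. Probab.} 10 (2005), 216--249.

\bibitem{CCL} E.~A. Carlen, M.~C. Carvalho, M.~Loss. Determination of the spectral gap for Kac's master equation and related stochastic evolution. \emph{Acta Math.} 191 (2003), 1--54.

\bibitem{Cesi} F.~Cesi. Quasi-factorization of the entropy and logarithmic Sobolev inequalities for Gibbs random fields. \emph{Probab. Theory Related Fields} 120 (2001), 569--584.

\bibitem{CE} D.~Cordero-Erausquin. Some applications of mass transport to Gaussian-type inequalities. \emph{Arch. Ration. Mech. Anal.} 161 (2002), 257--269.

\bibitem{EM} A.~El Alaoui, A.~Montanari. An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory} 68 (2022), 7423--7426.

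\bibitem{FMW} M.~Fradelizi, M.~Madiman, L.~Wang. Optimal concentration of information content for log-concave densities. In \emph{High dimensional probability VII}, Birkh\"auser, 2016, 45--60.

\bibitem{FFL} J.~Fritz, T.~Funaki, J.~L. Lebowitz. Stationary states of random Hamiltonian systems. \emph{Probab. Theory Related Fields} 99 (1994), 211--236.

\bibitem{GGM} A.~Giunti, Y.~Gu, J.-C. Mourrat. Heat kernel upper bounds for interacting particle systems. \emph{Ann. Probab.} 47 (2019), 1056--1095.

\bibitem{GY} C.~Gu, L.~Yang. Relaxation to equilibrium of conservative dynamics II: non-gradient exclusion processes. arXiv:2509.20797.

\bibitem{JLQY} E.~Janvresse, C.~Landim, J.~Quastel, H.-T. Yau. Relaxation to equilibrium of conservative dynamics I: zero-range processes. \emph{Ann. Probab.} 27 (1999), 325--360.

\bibitem{JKO} M.~Jara, T.~Komorowski, S.~Olla. Superdiffusion of energy in a chain of harmonic oscillators with noise. \emph{Comm. Math. Phys.} 339 (2015), 407--453.

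\bibitem{Kunita} H.~Kunita. \emph{Stochastic flows and stochastic differential equations}. Cambridge University Press, 1990.

\bibitem{LY} C.~Landim, H.-T. Yau. Convergence to equilibrium of conservative particle systems on $\Z^d$. \emph{Ann. Probab.} 31 (2003), 115--147.

\bibitem{LiLu} B.~Li, J.~Lu. Space-time HWI inequalities and the Wasserstein current for kinetic equations. arXiv:2611.04831.

\bibitem{Lu} J.~Lu. A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics. arXiv:2605.01933.

\bibitem{OS} S.~Olla, M.~Sasada. Macroscopic energy diffusion for a chain of anharmonic oscillators. \emph{Probab. Theory Related Fields} 157 (2013), 721--775.

\bibitem{OVY} S.~Olla, S.~R.~S. Varadhan, H.-T. Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. \emph{Comm. Math. Phys.} 155 (1993), 523--560.

\bibitem{OX} S.~Olla, L.~Xu. Equilibrium fluctuation for an anharmonic chain with boundary conditions in the Euler scaling limit. \emph{Nonlinearity} 33 (2020), 1466--1498.

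\bibitem{Spohn} H.~Spohn. Nonlinear fluctuating hydrodynamics for anharmonic chains. \emph{J. Stat. Phys.} 154 (2014), 1191--1227.

\bibitem{Villani} C.~Villani. \emph{Topics in optimal transportation}. American Mathematical Society, 2003.

\end{thebibliography}

\end{document}
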